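\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\HO}{\mathrm{H}\Omega}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\bch}{bch}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
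\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\title{The Hochschild cohomology ring of a singular variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a separated scheme of finite type over a field of characteristic $0$, with cotangent complex $L_X$. As a graded vector space, the Hochschild cohomology $\HH^*(X)$ is isomorphic to $\HT^*(X)=\bigoplus\Ext^p(\wedge^qL_X,\OO_X)$. For smooth $X$, a theorem of Kontsevich and Calaque--Van den Bergh says that a twist by the square root of the Todd class makes this an isomorphism of algebras. We settle the question of whether that theorem extends to singular $X$.

Theorem 1 says that it extends to all local complete intersections, and that so does C\u{a}ld\u{a}raru's conjecture on the module structure of Hochschild homology.

Theorems 2 and 3 say that it does not extend in general, however the isomorphism is corrected. The algebras $\HH^*(X)$ and $\HT^*(X)$ are not isomorphic for a Gorenstein point of length $7$, nor for an explicit Fano variety with Gorenstein rational singularities.

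\medskip
{\it Keywords:} Hochschild cohomology, cotangent complex, Hodge decomposition, Atiyah class, Todd class, Duflo isomorphism.

Mathematics Subject Classification 2020: 13D03, 14F08, 16E40, 17B35.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of main results}

The aim of this paper is to decide whether the description of the Hochschild cohomology ring given by Kontsevich \cite{Ko} remains valid when the variety is singular.

Let $X$ be a separated scheme of finite type over a field $k$ of characteristic $0$, and let $i:X\to X\times X$ be the diagonal. The algebra $\HH^*(X)=\Ext^*_{X\times X}(i_*\OO_X,i_*\OO_X)$ acts on $\HH_*(X)=\mathbb H^{-*}(X,Li^*i_*\OO_X)$. We write $\cup$ for the product and $\cap$ for the action. Let $S^q=\Sym^q(L_X[1])$ and put
$$\HT^n(X)=\bigoplus_q\Hom(S^q,\OO_X[n]),\qquad \HO_n(X)=\bigoplus_q\Hom(\OO_X[n],S^q).$$
The first is the algebra of derived polyvector fields, with product $\wedge$. It acts on the second by contraction, written $\ctr$. There are isomorphisms of graded vector spaces
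$$I^*:\HT^*(X)\to\HH^*(X),\qquad I_*:\HH_*(X)\to\HO_*(X).$$
This decomposition is due to Quillen \cite{Q} and Gerstenhaber--Schack \cite{GS} in the affine case, and to Buchweitz--Flenner \cite{BF} and Schuhmacher \cite{Sch} in general. The version used here is recalled in Section 2.

For smooth $X$ these are the Hochschild--Kostant--Rosenberg isomorphisms, and they need not respect products. Kontsevich \cite{Ko} stated, and Calaque and Van den Bergh \cite{CV} proved, that $I^*$ becomes an isomorphism of algebras after a twist by $\td_X^{1/2}$. The companion statement for $\HH_*(X)$ was conjectured by C\u{a}ld\u{a}raru \cite{Ca} and proved by Calaque, Rossi and Van den Bergh \cite{CRV}.

Much less was known for singular $X$. Buchweitz and Roberts \cite{BR} computed the ring $\HH^*(X)$ for affine complete intersections. Liao, Sti\'enon and Xu \cite{LSX} proved an analog of Kontsevich's theorem for finite dimensional $C^\infty$ dg manifolds. Bergeron and Wolfgang \cite{BW} showed that the particular map $I^*$ can fail to be multiplicative for a commutative algebra. As the smooth case shows, this leaves open whether a corrected isomorphism exists.

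If $X$ is a local complete intersection, then $T_X=L_X^\vee$ is a perfect complex. Its Atiyah class $\at$ defines the Todd class
$$\td_X=\exp\tr\log\frac{\at}{1-e^{-\at}}\in\HO_0(X).$$

\begin{thm}
Let $X$ be a local complete intersection. The isomorphisms $K^*(a)=I^*(\td_X^{1/2}\ctr a)$ and $K_*(f)=\td_X^{1/2}\wedge I_*(f)$ satisfy
$$K^*(a\wedge b)=K^*(a)\cup K^*(b),\qquad K_*(K^*(a)\cap f)=a\ctr K_*(f)$$
for all $a,b\in\HT^*(X)$ and $f\in\HH_*(X)$.
\end{thm}

Here $X$ need not be reduced or quasi-projective. In the affine case no correction is needed.

\begin{cor}
If $X$ is an affine local complete intersection, then $I^*$ is an isomorphism of algebras.
\end{cor}

For other schemes $L_X$ is not perfect, and the trace defining $\td_X$ is not available. One could hope for a substitute, at least when the singularities are mild. The next two theorems show that there is none.

\begin{thm}
Let $V$ be a vector space of finite dimension at least $5$, with a nondegenerate symmetric bilinear form admitting a totally isotropic plane. Let $A=k\oplus V\oplus k\omega$ be the graded algebra in which $uv=\langle u,v\rangle\omega$ for $u,v\in V$. Then the graded algebras $\HH^*(A)$ and $\HT^*(A)$ are not isomorphic.
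\end{thm}

Now let $B$ be the subring of
$$k[z_1,\dots,z_4,t_1,\dots,t_4]/(t_1z_1^2+t_2z_2^2+t_3z_3^2+t_4z_4^2)$$
fixed by the involution $(z,t)\mapsto(-z,t)$. Give the generators $z_iz_j$ and $t_i$ of $B$, and a new variable $w$, degree $1$.

\begin{thm}
Let $X$ be $\Spec B$ or its projective closure $\Proj B[w]$. Then $X$ is a normal Gorenstein variety of dimension $7$ with rational singularities, and in the second case it is Fano. The graded algebras $\HH^*(X)$ and $\HT^*(X)$ are not isomorphic.
\end{thm}

Thus Kontsevich's theorem holds for every hypersurface, but can fail for the quotient of a hypersurface by an involution. We do not treat the Gerstenhaber bracket, and we do not claim that the two algebras differ for every scheme that is not a local complete intersection.

\subsection{Structure of this paper}

Sections 2 and 3 apply to any $X$. They describe the Hochschild chain complex as the algebra of functions on a formal group with Lie coalgebra $L_X[1]$, and identify the coadjoint coaction with the Atiyah class. For smooth $X$ the Lie structure is due to Kapranov \cite{Ka}. Propositions 2 and 3 are then dual to results of Ramadoss \cite{R} on polydifferential operators, and we use his method of computing the Atiyah class. See also Markarian \cite{M} and Roberts--Willerton \cite{RW}, and Hennion \cite{H} for derived stacks.

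Section 4 deduces Theorem 1 from a form of Duflo's theorem in tensor categories. That result (Theorem 4) is proved in the Appendix.

Section 5 gives a first order obstruction to the existence of any isomorphism between the two algebras, and uses it to prove Theorem 2.

Section 6 proves Theorem 3 by transferring the obstruction from a point to a normal variety. The hypersurface used for the transfer is the one that appears in Kn\"orrer periodicity and in the theorem of Isik \cite{Is}, although we do not need these results.

\subsection*{Notation}

We write $\OO$ for $\OO_X$ and $D(X)$ for the derived category of $\OO$-modules. Outside the Appendix, an unadorned $\Hom$ is taken in $D(X)$. The Koszul sign rule is in force. The index $q$ in the definitions of $\HT^*$ and $\HO_*$ is called the {\it weight}. For $J\in\HO_0(X)$, the class $J\ctr a$ is the composite of $a$ with multiplication by $J$ on $\bigoplus_qS^q$.

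\section{The Hochschild chain complex of a singular scheme}

\subsection{The Hopf algebra structure}

Let $\CC_n$ be the sheaf associated with $U\mapsto\OO(U)^{\otimes_k(n+1)}$, placed in cohomological degree $-n$. We write its sections as $g_0[g_1|\dots|g_n]$, with $\OO$ acting on $g_0$. The Hochschild boundary
\begin{multline*}
d(g_0[g_1|\dots|g_n])=g_0g_1[g_2|\dots|g_n]+\sum_{j=1}^{n-1}(-1)^jg_0[\dots|g_jg_{j+1}|\dots]\\
+(-1)^ng_0g_n[g_1|\dots|g_{n-1}]
\end{multline*}
makes $\CC$ a bounded above complex of flat $\OO$-modules. It is a commutative dg Hopf algebra over $\OO$ for the shuffle product \cite[4.2]{L} and the coproduct
$$\Delta(g_0[g_1|\dots|g_n])=\sum_{j=0}^ng_0[g_1|\dots|g_j]\otimes[g_{j+1}|\dots|g_n].$$
The map $\Delta$ commutes with $d$ because the term in which $g_j$ leaves the end of the first bracket cancels the term in which it leaves the start of the second.

\begin{prop}
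We have $\HH^n(X)=\Hom(\CC,\OO[n])$ and $\HH_n(X)=\Hom(\OO[n],\CC)$. For $a\in\HH^n(X)$,
\begin{equation}\label{central}
(a\otimes\id)\Delta=(\id\otimes a)\Delta\quad\text{in }\Hom(\CC,\CC[n]).
\end{equation}
Moreover $a\cup b=(a\otimes b)\Delta$ and $a\cap f=(a\otimes\id)\Delta f$.
\end{prop}

\begin{proof}
Put $\OO^e=\OO\otimes_k\OO$. The stalks of $i^{-1}\OO_{X\times X}$ are localizations of those of $\OO^e$, so we may compute over $\OO^e$. The sheafified bar complex $\varepsilon:\BB\to\OO$ is a flat $\OO^e$-resolution, and $\CC=\OO\otimes_{\OO^e}\BB$. The first assertion follows by adjunction, as in Swan \cite{Sw}.

Represent $a$ by a map of complexes $\CC\to N[n]$, where $N$ is bounded and $\OO\to N$ is a quasi-isomorphism. Let $\tilde a:\BB\to N[n]$ be its adjoint. Deconcatenation gives a map $\tilde\Delta:\BB\to\BB\otimes_\OO\BB$ with counit $\varepsilon$. The maps $(\tilde a\otimes\id)\tilde\Delta$ and $(\id\otimes\tilde a)\tilde\Delta$ both become $\tilde a$ when $\varepsilon$ is applied to the remaining factor $\BB$. Hence both represent $a\in\Ext^n_{\OO^e}(\OO,\OO)$.

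The terms of their targets are induced along one of the two flat maps $\OO\to\OO^e$, so they are acyclic for $\OO\otimes_{\OO^e}-$. Applying this functor shows that both sides of \eqref{central} equal $Li^*(a)$. The product and the action are given by composition with $Li^*(a)$, which proves the last assertion.
\end{proof}

\subsection{The decomposition}

Let $\CC_+$ be the augmentation ideal, let $\EE=\CC_+/\CC_+^2$ be the Harrison complex, and let $\pr:\CC\to\EE$ be the projection. The map $\Delta-\Delta^{op}$ induces a Lie cobracket $\delta:\EE\to\EE\otimes\EE$. The logarithm $e=\log(\id)$ for the convolution product is a map of complexes. It kills $\OO$ and $\CC_+^2$, and induces a section $\EE\to\CC$ of $\pr$. We regard $\EE$ as a subcomplex of $\CC$ by this section. Let $x,y:\EE\to\CC\otimes\CC$ be its inclusions into the two factors.

\begin{prop}
(i) The map $\Sym\EE\to\CC$ is an isomorphism of dg algebras.

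(ii) The restriction of $\Delta$ to $\EE$ is the Campbell--Hausdorff series $\bch(x,y)=\log(e^xe^y)$, with brackets formed by means of $\delta$.

(iii) There is a natural isomorphism $\EE\cong L_X[1]$ in $D(X)$.
\end{prop}

\begin{proof}
On stalks, (i) is the decomposition of a shuffle algebra by the Eulerian idempotents \cite[4.5]{L}, dual to the Poincar\'e--Birkhoff--Witt theorem for a free Lie algebra.

Let $i_1,i_2:\CC\to\CC\otimes\CC$ be the two inclusions. Then $\Delta$ is the convolution $i_1*i_2$. All three maps are algebra homomorphisms, so $\Delta e=\log(i_1*i_2)=\bch(i_1e,i_2e)$. This is (ii).

Let $\PP\to\OO$ be the standard simplicial resolution by polynomial $k$-algebras \cite{Il}, and form $\CC(\PP)$ and $\EE(\PP)$ in each simplicial degree. By the K\"unneth formula, $\CC(\PP)\to\CC$ is a quasi-isomorphism. So is its direct summand $\EE(\PP)\to\EE$. The map $\EE(\PP)\to\Omega_\PP[1]$ given by $g_0[g_1]\mapsto g_0\,d_{dR}g_1$ is a quasi-isomorphism, by the Hochschild--Kostant--Rosenberg theorem for polynomial algebras. This proves (iii).
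\end{proof}

The resulting isomorphism $\CC\cong\bigoplus_qS^q$ defines $I^*$ and $I_*$. From now on we treat these maps as identifications. Write $\Delta=\sum_{j\ge0}\Delta_j$, where $\Delta_j$ raises the total weight by $j$, and put
$$\mu_j(a,b)=(a\otimes b)\Delta_j.$$
Thus $\mu_j$ lowers the weight by $j$, and $\cup=\sum_j\mu_j$. The map $\Delta_0$ is the usual coproduct of a symmetric algebra. Hence $\mu_0=\wedge$ and $a\ctr f=(a\otimes\id)\Delta_0f$.

\begin{cor}
If $a\in\HT^*(X)$ and $j$ is odd, then $(a\otimes\id)\Delta_j=0$ on each $S^q$. In particular, $\cup=\mu_0+\mu_2+\mu_4+\cdots$.
\end{cor}

\begin{proof}
Since $\bch(y,x)=-\bch(-x,-y)$, we have $\Delta_j^{op}=(-1)^j\Delta_j$. Take $a$ homogeneous and compare weights in \eqref{central}.
\end{proof}

We shall also need coefficients. For a homomorphism $B\to R$ of commutative $k$-algebras, let $\HT^n(B,R)=\bigoplus_q\Hom_{D(B)}(S^q,R[n])$. The same formula defines operations $\mu_j$ on $\HT^*(B,R)$, and their sum $\cup$ is associative. They commute with the maps induced by homomorphisms $B'\to B$ and $R\to R'$. The operations on $\HT^*(X)$ commute with restriction to open subsets.

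\section{The Atiyah class of $\CC$}

Recall from Illusie \cite[IV.2.3]{Il} that a bounded above complex $M$ has an Atiyah class $M\to L_X[1]\otimes M$. It is the class of the extension of principal parts of a flat model of $M$ over $\PP$. It is natural for morphisms in $D(X)$, and it vanishes for $M=\OO[n]$. Put
$$\gamma=(\pr\otimes\id)(\Delta-\Delta^{op}):\CC\to\EE\otimes\CC.$$

\begin{prop}
The map $\gamma$ is the derivation of $\Sym\EE$ extending $\delta$. Up to a sign depending only on conventions, it is the Atiyah class of $\CC$.
\end{prop}

\begin{proof}
Since $\Delta$ and $\Delta^{op}$ are algebra homomorphisms, $\gamma$ is a derivation. By Proposition 2, its restriction to $\EE$ is the part of $\bch(x,y)-\bch(y,x)$ that is linear in $x$. This is
$$\frac{\ad y}{e^{\ad y}-1}\,x-\frac{\ad y}{1-e^{-\ad y}}\,x=[x,y].$$

The formula $\nabla(g_0[g_1|\dots|g_n])=d_{dR}g_0\otimes[g_1|\dots|g_n]$ defines a connection on each term of $\CC(\PP)$, compatible with the simplicial maps. It splits the extension of principal parts term by term. The Atiyah class is therefore represented by $\nabla d-d\nabla$, which sends $g_0[g_1|\dots|g_n]$ to
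$$g_0\,d_{dR}g_1\otimes[g_2|\dots|g_n]+(-1)^ng_0\,d_{dR}g_n\otimes[g_1|\dots|g_{n-1}].$$
This is the map $\gamma$ for $\PP$, followed by the quasi-isomorphism $\EE(\PP)\to\Omega_\PP[1]$.
\end{proof}

The naturality of the Atiyah class gives the following.

\begin{cor}
Every $a\in\HT^*(X)$ and every $f\in\HO_*(X)$ is invariant, in the sense that $(\id\otimes a)\gamma=0$ and $\gamma f=0$ in $D(X)$.
\end{cor}

\begin{lem}
Let $\chi\in\HT^2(B,B)$ have weight $1$. Then the operations $\mu_j$ on $\HT^*(B,R)$ are bilinear with respect to wedge multiplication by $\chi$.
\end{lem}

\begin{proof}
For $j\ge1$, the class $\mu_j(\chi,a)$ is computed from the term $(\ad y)^jx$ of $\bch(x,y)$. In that term $\chi$ is applied to an output of $\delta$, and $(\id\otimes\chi)\delta=0$ by Corollary 3. Hence $\chi\cup a=\chi\wedge a$, and in the same way $a\cup\chi=a\wedge\chi$. Now use the associativity of $\cup$ and compare weights.
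\end{proof}

\section{Local complete intersections}

\begin{thmone}
Let $X$ be a local complete intersection. Then
$$K^*(a\wedge b)=K^*(a)\cup K^*(b),\qquad K_*(K^*(a)\cap f)=a\ctr K_*(f)$$
for all $a,b\in\HT^*(X)$ and $f\in\HH_*(X)$.
\end{thmone}

\begin{proof}
The complex $\EE\cong L_X[1]$ is perfect. It is thus a dualizable Lie coalgebra in $D(X)$, with dual $\g=T_X[-1]$. Let $\ad x:\g\to\EE\otimes\g$ be the transpose of the bracket of $\g$, and put
$$J=\exp\Big(\frac12\tr\log\frac{1-e^{-\ad x}}{\ad x}\Big).$$
The complex $S^q$ lies in degrees $\le-q$. So only finitely many weights occur in each $\HT^n(X)$ and each $\HO_n(X)$, and $J$ is a unit of $\HO_0(X)$. By Proposition 2 and Corollary 3, Theorem 4 of the Appendix applies to all $a$, $b$ and $f$. In view of Proposition 1, it says that
\begin{equation}\label{duflo}
\begin{aligned}
(J\ctr a)\cup(J\ctr b)&=J\ctr(a\wedge b),\\
J\wedge\big((J\ctr a)\cap f\big)&=a\ctr(J\wedge f).
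\end{aligned}
\end{equation}

It remains to identify $J$. Since $\EE$ is a direct summand of $\CC$, Proposition 3 shows that $\pm\delta$ is the Atiyah class of $\EE$. Hence $\pm\ad x$ is the Atiyah class of $T_X[-1]$. An odd shift changes the sign of the trace. Therefore $J$ is either $\td_X^{1/2}$ or its image under the involution that multiplies weight $q$ by $(-1)^q$. By Corollary 2 this involution preserves all the operations in \eqref{duflo}. So in both cases \eqref{duflo} holds with $\td_X^{1/2}$ in place of $J$.
\end{proof}

If $X$ is affine, then $\Hom(\OO,S^q)=0$ for $q>0$, so $\td_X=1$. This proves Corollary 1.

\section{An obstruction, and a Gorenstein point}

\subsection{The obstruction}

By Corollary 2, the product $\cup$ is a deformation of $\wedge$ with leading term $\mu_2$. The following lemma is an instance of the orbit argument of Nijenhuis and Richardson \cite{NR}.

\begin{lem}
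Let $H$ be a finite dimensional vector space graded by weight, with bilinear products $\mu_0=\wedge,\mu_2,\mu_4,\dots$ such that $\mu_j$ lowers the weight by $j$. Suppose that the algebras $(H,\mu_0)$ and $(H,\sum\mu_j)$ are isomorphic. Then there is a linear map $\phi:H\to H$, lowering the weight by $2$, such that
\begin{equation}\label{cob}
\mu_2(a,b)=\phi(a)\wedge b+a\wedge\phi(b)-\phi(a\wedge b).
\end{equation}
If $H$ has further gradings, compatible with the weight and preserved by all $\mu_j$, then $\phi$ may be chosen to preserve them.
\end{lem}

\begin{proof}
The equation \eqref{cob} is linear in $\phi$, so we may assume that $k$ is algebraically closed. Let $\mathbf O$ be the orbit of $\mu_0$ under $GL(H)$ in the space of bilinear products. It is a smooth locally closed subvariety.

For $s\ne0$, rescaling the weight spaces carries $\sum\mu_{2j}$ to $\sum s^{2j}\mu_{2j}$. Hence every point of the curve $u\mapsto\sum u^j\mu_{2j}$ lies in $\mathbf O$. Its derivative $\mu_2$ at $u=0$ is therefore tangent to $\mathbf O$. In characteristic $0$, this tangent space is the image of the Lie algebra of $GL(H)$. This gives \eqref{cob} for some $\phi$. Finally, replace $\phi$ by its component of the required multidegree.
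\end{proof}

\subsection{Proof of Theorem 2}

Let $A=k\oplus V\oplus k\omega$ be as in Theorem 2.

\begin{prop}
There is a class $\pi\in\HT^2(A)$ of weight $2$, homogeneous for the grading of $A$, such that $\pi\wedge\pi=0$ and $\mu_2(\pi,\pi)\ne0$.
\end{prop}

\begin{proof}
{\it Step 1} (The class $\pi$). Choose two orthogonal hyperbolic pairs $u,u'$ and $v,v'$ in $V$. Choose a vector $r$ orthogonal to both pairs, with $\langle r,r\rangle\ne0$. Let $\Phi$ be the alternating trilinear form $\langle u',-\rangle\wedge\langle v',-\rangle\wedge\langle r,-\rangle$, normalized as a determinant. Define $\pi:V\times V\to V$ by
$$\langle\pi(v_1,v_2),v_3\rangle=\Phi(v_1,v_2,v_3).$$
Extend $\pi$ to $A\times A$ by letting it vanish when either argument is $1$ or $\omega$. For $v_1,v_2,v_3\in V$ we have
$$\pi(v_1,v_2)v_3+v_2\pi(v_1,v_3)=0=\pi(v_1,v_2v_3),$$
and the other cases of the Leibniz rule are trivial. So $\pi$ is an alternating biderivation, that is, a Hochschild $2$-cocycle of weight $2$. Note that $\pi(u,v)=r$.

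{\it Step 2} (The wedge square). The class $\pi\cup\pi$ is represented by the cocycle $(g_1,\dots,g_4)\mapsto\pi(g_1,g_2)\pi(g_3,g_4)$. Its component $\pi\wedge\pi$ of weight $4$ is the antisymmetrization of this cocycle. In each argument, $\pi$ factors through the same three dimensional quotient space of $A$. Hence $\pi\wedge\pi=0$. Also $\mu_4(\pi,\pi)=0$, since on an affine scheme there are no classes of weight $0$ and positive degree. Thus $\pi\cup\pi=\mu_2(\pi,\pi)$.

{\it Step 3} (The cup square). Consider the tensor
$$\theta=[u|u|v|v]-[v|u|u|v]+[v|v|u|u]-[u|v|v|u].$$
It changes sign under cyclic rotation of the four factors. Let $c:A^{\otimes3}\to A$ be any cochain. Since $u^2=uv=v^2=0$, its coboundary satisfies
$$dc(g_1,g_2,g_3,g_4)=g_1c(g_2,g_3,g_4)+g_4c(g_1,g_2,g_3)$$
whenever all $g_j$ lie in $\{u,v\}$. It follows that $dc(\theta)=0$. On the other hand,
$$(\pi\cup\pi)(\theta)=2\pi(u,v)^2=2\langle r,r\rangle\omega\ne0.$$
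So $\pi\cup\pi$ is not a coboundary.
\end{proof}

\begin{thmtwo}
The graded algebras $\HH^*(A)$ and $\HT^*(A)$ are not isomorphic.
\end{thmtwo}

\begin{proof}
An isomorphism would induce one between the finite dimensional quotients by the classes of degree greater than $4$. Let $\phi$ be given by Lemma 2. The class $\phi(\pi)$ has degree $2$ and weight $0$, so it vanishes. As $\pi\wedge\pi=0$, equation \eqref{cob} gives $\mu_2(\pi,\pi)=0$. This contradicts Proposition 4.
\end{proof}

\section{Normal varieties}

\subsection{The varieties}

Let $Z\subset k[z_1,\dots,z_4]$ be the ring of even polynomials, and put $s_i=z_i^2$. Then $Z$ is a free module over $k[s]=k[s_1,\dots,s_4]$, with the even squarefree monomials as a basis. The quotient $A=Z/(s)$ is an algebra of the kind in Theorem 2. Here $\omega=z_1z_2z_3z_4$, and the six monomials $z_iz_j$ with $i<j$ form three orthogonal hyperbolic pairs spanning $V$. We have
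$$B=Z[t]/(W),\qquad W=\sum s_it_i,\qquad B/(s)=A[t].$$
All these rings are bigraded, by the degrees in $z$ and in $t$.

\begin{prop}
The schemes $\Spec B$ and $Y=\Proj B[w]$ are normal Gorenstein varieties of dimension $7$ with rational singularities, and $\omega_Y\cong\OO_Y(-5)$.
\end{prop}

\begin{proof}
The hypersurface $W=0$ in $\mathbb A^8$ is connected, and is singular only along $z=0$, which has codimension $3$ in it. So it is a normal variety. Its blow-up along $z=0$ is a vector bundle over $\mathbb P^3$, and the exceptional divisor has discrepancy $3-2=1$. The hypersurface thus has rational singularities, and so does its quotient $\Spec B$ \cite[5.22 and 5.13]{KM}.

In the grading that defines $Y$, the ring $A$ is Gorenstein with socle in degree $2$. Hence $Z$ is Gorenstein with canonical module $Z(-2)$, and $B[w]$ is Gorenstein with canonical module $B[w](-5)$. Since $B[w]$ is generated in degree $1$, the assertions about $Y$ follow.
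\end{proof}

\subsection{A homomorphism to $\HT^*(A)[\chi^{\pm1}]$}

The map $L_B\to L_{B/Z[t]}=B[1]$ defines a class $\chi\in\HT^2(B)$ of weight $1$ and $t$-degree $-1$. We use the same letter for a variable with the same multidegree. We extend the operations $\mu_j$ from $\HT^*(A)$ to $\HT^*(A)[\chi^{\pm1}]$ bilinearly over $k[\chi^{\pm1}]$.

\begin{prop}
There is a linear map $\rho:\HT^*(B)\to\HT^*(A)[\chi^{\pm1}]$ with the following properties.

(i) It sends $\chi$ to $\chi$, preserves the degree, the weight and the bigrading, and commutes with every $\mu_j$.

(ii) For some $m\ge0$ there is a homogeneous class $\alpha\in\HT^*(B)$ with $\alpha\wedge\alpha=0$ and $\rho(\alpha)=\chi^m\pi$.
\end{prop}

\begin{proof}
{\it Step 1} (Models for the wedge products). Choose a graded resolution $\tilde Z\to Z$ by a semifree commutative dg algebra over $k[s]$, with finitely many variables in each cohomological degree. Since $Z$ is flat over $k[s]$, the algebra $\tilde A=\tilde Z/(s)$ resolves $A$. The algebra $\tilde B=\tilde Z[t,\epsilon]$, with $d\epsilon=W$, resolves $B$. Setting $s=\epsilon=0$ gives a lift $\tilde B\to\tilde A[t]$ of $B\to A[t]$.

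These resolutions compute the cotangent complexes. Put
$$Q=\Sym_Z\big(\Der_{k[s]}(\tilde Z,Z)[-1]\big),\qquad \bar Q=Q/(s).$$
Then $Q$ is a commutative dg algebra that is free over $k[s]$, and the cohomology of $\bar Q$ is $(\HT^*(A),\wedge)$.

To compute $(\HT^*(B),\wedge)$, we take derivations of $\tilde B$ with values in the dg algebra $Z[t,\epsilon]$, which is quasi-isomorphic to $B$. This gives the dg algebra
$$Q_B=Q[t,\epsilon,\sigma,\tau,\chi].$$
Up to sign, $\sigma_i$, $\tau_i$ and $\chi$ are the derivations $\partial/\partial s_i$, $\partial/\partial t_i$ and $\partial/\partial\epsilon$. They have weight $1$ and degrees $1$, $1$ and $2$. The differential extends that of $Q$, and we choose the signs so that
$$d\epsilon=W,\qquad d\tau_i=s_i\chi,\qquad d\sigma_i=t_i\chi+\kappa_i,\qquad dt_i=d\chi=0.$$
Here $\kappa_i\in Q$ is the cocycle of degree $2$ and weight $1$ obtained by differentiating the differential of $\tilde Z$ with respect to $s_i$.

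In the same way, the natural maps
\begin{equation}\label{zigzag}
\HT^*(B)\longrightarrow\HT^*(B,A[t])\xleftarrow{\ \iota\ }\HT^*(A[t])
\end{equation}
are induced by the quotient map and the inclusion
$$Q_B\longrightarrow\bar Q[t,\sigma,\tau,\chi]\longleftarrow\bar Q[t,\tau].$$

{\it Step 2} (Construction of $\rho$). Define a map of dg algebras
$$\rho':\bar Q[t,\sigma,\tau,\chi]\to\bar Q[\chi^{\pm1}],\qquad \sigma_i,\tau_i\mapsto0,\quad t_i\mapsto-\kappa_i\chi^{-1}.$$
It preserves all the gradings. Let $\rho$ be the map induced on cohomology by the composite of $\rho'$ with the quotient map.

Once $\chi$ is inverted, the elements $d\sigma_i$ can replace the $t_i$ as polynomial variables. Thus
\begin{equation}\label{split}
Q[t,\sigma,\tau,\chi^{\pm1}]=Q[\tau,\chi^{\pm1}]\otimes k[\sigma,d\sigma],
\end{equation}
and the last factor has cohomology $k$. The same holds with $\bar Q$ in place of $Q$.

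{\it Step 3} (Compatibility with the $\mu_j$). Both maps in \eqref{zigzag} commute with the $\mu_j$. It therefore suffices to prove that the map induced by $\rho'$ does so. Consider the subspace
$$\Gamma=\HT^*(A)\otimes\wedge(\tau)\ \subset\ \HT^*(A)\otimes k[t]\otimes\wedge(\tau)=\HT^*(A[t]).$$
It consists of the classes fixed by all translations of $t$. By naturality it is closed under the $\mu_j$.

On $\Gamma$, the map $\rho'\iota$ is obtained by setting $\tau=0$. So it agrees there with the map $\HT^*(A[t],A[t])\to\HT^*(A,A)$ induced by the inclusion $A\to A[t]$ and by evaluation at $t=0$. Hence $\rho'\iota$ commutes with the $\mu_j$ on $\Gamma$.

By \eqref{split} for $\bar Q$, every class in $\HT^*(B,A[t])$ lies in $k[\chi]\cdot\iota(\Gamma)$ after multiplication by a power of $\chi$. By Lemma 1 the $\mu_j$ are $k[\chi]$-bilinear, and $\chi$ is invertible in the target. This proves (i).

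{\it Step 4} (Construction of $\alpha$). Let $Q'=Q[t,\sigma,\tau,\chi]$, a dg subalgebra of $Q_B$. The first factor in \eqref{split} is the Koszul complex of the regular sequence $s_1\chi,\dots,s_4\chi$ on $Q[\chi^{\pm1}]$. It follows that the map of Step 2 induces an isomorphism of algebras
$$H^*(Q')[\chi^{-1}]\cong\HT^*(A)[\chi^{\pm1}].$$
The preimage of $\pi$ is homogeneous and has square zero. Multiplying it by a large power $\chi^m$, we obtain a homogeneous class in $H^*(Q')$ whose square is already zero in $H^*(Q')$. Let $\alpha$ be its image in $\HT^*(B)$.
\end{proof}

We next pass to the projective closure $Y$, in which $\Spec B$ is the open set $w\ne0$. The two dimensional torus that defines the bigrading acts on $Y$, so the finite dimensional spaces $\HT^n(Y)$ are bigraded too. The variety $Y$ is a Cartier divisor in $\Proj Z[t,w]$, with conormal bundle $\OO_Y(-2)$. The composite
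$$L_Y\longrightarrow\OO_Y(-2)[1]\xrightarrow{\ w^2\ }\OO_Y[1]$$
extends $\chi$ to a class on $Y$, again denoted by $\chi$.

\begin{lem}
Restriction gives an isomorphism of algebras under $\wedge$,
$$\HT^*(Y)[\chi^{-1}]\cong\HT^*(B)[\chi^{-1}].$$
\end{lem}

\begin{proof}
Let $U\subset Y$ be an affine open set with a trivialization of $\OO_Y(1)$, and let $U_w=U\cap\Spec B$. On $U$, the section $w$ is a function and it divides $\chi$. The complexes $S^q$ are bounded above with coherent cohomology, so $\HT^*(U_w)=\HT^*(U)[w^{-1}]$. Hence $\HT^*(U)\to\HT^*(U_w)$ becomes an isomorphism when $\chi$ is inverted.

Finitely many such sets cover $Y$, and their intersections are of the same kind. Localization is exact, so the lemma follows from the Mayer--Vietoris sequences.
\end{proof}

\subsection{Proof of Theorem 3}

In view of Proposition 5, only the following part remains to be proved.

\begin{thmthree}
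For $X=\Spec B$ and for $X=Y$, the graded algebras $\HH^*(X)$ and $\HT^*(X)$ are not isomorphic.
\end{thmthree}

\begin{proof}
If $X=Y$, we write $\rho$ also for the composite of $\rho$ with restriction to $\Spec B$. By Proposition 6 and Lemma 3, for large $m$ there is in both cases a homogeneous $\alpha\in\HT^*(X)$ with
$$\alpha\wedge\alpha=0,\qquad\rho(\alpha)=\chi^m\pi.$$
It has degree $2m+2$, weight $m+2$ and $t$-degree $-m$. Suppose that there is an isomorphism of graded algebras $\HT^*(X)\to\HH^*(X)$.

{\it Step 1} (Reduction to finite dimension). If $X=Y$, let $\mathfrak a$ be the span of the classes of degree greater than $4m+4$.

If $X=\Spec B$, the isomorphism restricts in degree $0$ to an automorphism of $B$. By functoriality this extends to an automorphism of $\HT^*(B)$. We may therefore assume that the isomorphism is $B$-linear. Let $\mathfrak m$ be the homogeneous maximal ideal of $B$. Let $\mathfrak a$ be spanned by $\mathfrak m^N\HT^*(B)$ and the classes of degree greater than $4m+4$. Each $\HT^n(B)$ is a finitely generated bigraded $B$-module. So for large $N$, the space $\mathfrak a$ contains no nonzero class with the same degree and bidegree as $\mu_2(\alpha,\alpha)$.

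In both cases $\mathfrak a$ is homogeneous for all the gradings, is an ideal for every $\mu_j$, and is preserved by the isomorphism. The quotient $\HT^*(X)/\mathfrak a$ is finite dimensional.

{\it Step 2} (The contradiction). Apply Lemma 2 to this quotient, and let $\beta\in\HT^*(X)$ be a homogeneous lift of $\phi(\alpha)$. Since $\alpha\wedge\alpha=0$, equation \eqref{cob} gives
$$\mu_2(\alpha,\alpha)=2\,\alpha\wedge\beta$$
modulo $\mathfrak a$. By the choice of $\mathfrak a$, this holds in $\HT^*(X)$ itself.

The class $\beta$ has degree $2m+2$, weight $m$ and $t$-degree $-m$. Therefore $\rho(\beta)=\chi^mc$, where $c\in\HT^2(A)$ has weight $0$. Such a class is zero. Applying $\rho$ to the last equation gives $\chi^{2m}\mu_2(\pi,\pi)=0$, which contradicts Proposition 4.
\end{proof}

\section*{Appendix}

This appendix proves the form of Duflo's theorem used in Section 4. The argument is that of Kashiwara and Vergne \cite{KV}, arranged so that it makes sense in a tensor category. Diagrammatic forms of Duflo's theorem and of the Kashiwara--Vergne equations appear in Bar-Natan--Le--Thurston \cite{BLT} and Bar-Natan--Dancso \cite{BD}.

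Let $\mathcal D$ be a $\mathbb Q$-linear, idempotent complete, symmetric monoidal category with unit $\mathbf 1$. Let $E$ be a dualizable Lie coalgebra in $\mathcal D$, with dual Lie algebra $\g$. Put
$$S=\prod_q\Sym^qE,\qquad P=S\hat\otimes S=\prod_q\Sym^q(E\oplus E).$$
These products are formal. A morphism between such objects is a matrix of morphisms of $\mathcal D$ with finitely many nonzero entries into each factor of the target.

The spaces $\Hom(\mathbf 1,P)$, $\g_P=\Hom(\mathbf 1,P\otimes\g)$ and $M_P=\Hom(\g,P\otimes\g)$ are an ordinary commutative algebra, Lie algebra and associative algebra respectively. There are a Lie homomorphism $\ad:\g_P\to M_P$ and a trace $\tr:M_P\to\Hom(\mathbf 1,P)$, which kills commutators. Derivations of $P$ act on all three spaces, compatibly with these structures.

Let $x,y\in\g_P=\Hom(E,P)$ be the two inclusions of $E$, and put $z=\bch(x,y)$. Let $\Delta,\Delta_0:S\to P$ be the algebra maps that restrict on $E$ to $z$ and to $x+y$. Put
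$$J(x)=\exp\Big(\frac12\tr\log\frac{1-e^{-\ad x}}{\ad x}\Big),\qquad h(x)=\frac12\tr\Big(\frac{\ad x}{e^{\ad x}-1}-1\Big).$$
We write $J:S\to S$ for multiplication by $J(x)$.

Let $\xi:\g\otimes S\to S$ be the family of derivations that sends $x$ to $[x,-]$. Up to sign, it is the transpose of the derivation $\gamma$ extending the cobracket. A morphism $a:S\to M$ is called invariant if $a\xi=0$. A morphism $f:M\to S$ is called invariant if $\xi(\id\otimes f)=0$. The homogeneous components of an invariant morphism are invariant.

\begin{thm}
Let $a:S\to M$, $b:S\to M'$ and $f:M'\to S$ be invariant. Then

(i) $(aJ\otimes bJ)\Delta=(a\otimes b)\Delta_0J$,

(ii) $(aJ\otimes J)\Delta f=(a\otimes\id)\Delta_0Jf$.
\end{thm}

\begin{proof}
{\it Step 1} (The Kashiwara--Vergne equations). For a Lie series $F(x,y)$, its partial derivatives $\partial_xF$ and $\partial_yF$ are associative series in $\ad x$ and $\ad y$. Alekseev and Meinrenken \cite{AM} proved that there are real Lie series $F$ and $G$ such that
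\begin{gather}
x+y-\bch(y,x)=(1-e^{-\ad x})F+(e^{\ad y}-1)G,\label{kv1}\\
\tr(\partial_xF\,\ad x+\partial_yG\,\ad y)=h(x)+h(y)-h(z).\label{kv2}
\end{gather}
The first equation holds in the completed free Lie algebra, and the second holds in every finite dimensional real Lie algebra. Another proof is given in \cite{AT}.

Compare \eqref{kv2} for $\mathfrak{gl}_n$ and for $\mathfrak{gl}_n\ltimes\mathbb R^n$, with $x,y\in\mathfrak{gl}_n$. We see that it holds for the traces of arbitrary pairs of matrices. It is therefore an identity of associative series modulo commutators. Both equations are affine linear in $(F,G)$, with rational coefficients. Applying a $\mathbb Q$-linear retraction $\mathbb R\to\mathbb Q$, we may take $F$ and $G$ rational. The equations then hold for our $x,y\in\g_P$.

The linear part of \eqref{kv2} shows that the linear term of $G$ is a multiple of $x$. The pair $(z-x,z-y)$ solves the associated homogeneous equations, because $e^{-\ad x}z=e^{\ad y}z$ and $\partial_xz\,\ad x+\partial_yz\,\ad y=\ad z$. After subtracting a multiple of this pair, we may assume that $G$ has no linear term. Then $\tr\ad G=0$.

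{\it Step 2} (A differential equation). Let $N$ be the Euler derivation, which multiplies $\Sym^q$ by $q$. Let $v$ be the derivation of $P$ with $v(x)=[x,F]$ and $v(y)=[y,G]$. Let $\lambda$ denote either side of \eqref{kv2}. In the completed free associative algebra, \eqref{kv1} gives
$$(N-v)(e^xe^y)=e^x\bch(y,x)\,e^y=ze^z.$$
The differential of the exponential at $z$ is injective and sends $z$ to $ze^z$. Hence $(N-v)z=z$, which means that $(N-v)\Delta=\Delta N$.

We have $N\log J(x)=h(x)$. Also $v$ kills $J(x)$ and $J(y)$, since the trace kills commutators. So the element $D=J(x)J(y)J(z)^{-1}$ satisfies $(N-v)D=\lambda D$.

Put $\Psi=D\cdot\Delta:S\to P$. Write $\Psi=\sum_{j\ge0}\Psi_j$, where $\Psi_j$ raises the polynomial degree by $j$. Then $\Psi_0=\Delta_0$ and $\Psi J=(J\otimes J)\Delta$. The preceding calculation gives
\begin{equation}\label{ode}
\sum_jj\,\Psi_j=N\Psi-\Psi N=(v+\lambda)\Psi.
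\end{equation}

{\it Step 3} (Factoring $v+\lambda$). Let $\eta:\g\otimes P\to P$ be a family of derivations, and let $u\in\g_P$. Inserting $u$ in the first argument of $\eta$ gives a derivation $\eta_u$ of $P$. Applying $\eta$ to the coefficients of $u$ gives an element $\eta(u)\in M_P$. Consider the composite
$$T(\eta,u):P\xrightarrow{\ u\,\cdot\ }\g\otimes P\xrightarrow{\ \eta\ }P.$$
The Leibniz rule for $\eta$ says that $T(\eta,u)=\eta_u+\tr\eta(u)$. For vector spaces, this is the formula $\sum\eta_i(u^i\psi)=\sum u^i\eta_i(\psi)+\sum\eta_i(u^i)\psi$.

Let $\xi^x$ and $\xi^y$ denote $\xi$ acting on the two factors of $P$. By the chain rule, $\xi^x(F)=\partial_xF\,\ad x$ and $\xi^y(G)=\partial_yG\,\ad y$. Therefore
\begin{equation}\label{factor}
\begin{aligned}
v+\lambda&=T(\xi^x,F)+T(\xi^y,G)\\
&=T(\xi^x,F-G)+T(\xi^x+\xi^y,G).
\end{aligned}
\end{equation}

{\it Step 4} (Proof of (i)). We may assume that $a$ and $b$ are homogeneous. By invariance and the first line of \eqref{factor}, we have $(a\otimes b)(v+\lambda)=0$. So \eqref{ode} gives $\sum_jj(a\otimes b)\Psi_j=0$. The terms of this sum are defined on different factors of $S$, and hence vanish separately. Thus $(a\otimes b)\Psi=(a\otimes b)\Delta_0$. Composing with $J$ proves (i).

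{\it Step 5} (Proof of (ii)). Put $\eta=\xi^x+\xi^y$. By the Jacobi identity, $\eta(u)=\ad u$ for every Lie series $u$ in $x$ and $y$. It follows that $\Delta$ is equivariant, and that $J$ and $D$ are invariant. It also follows that $T(\eta,G)=\eta_G+\tr\ad G=\eta_G$.

Let $g$ be a homogeneous component of $Jf$. Then $g$ is invariant, so $\Psi g$ is killed by $\eta$, and hence by $\eta_G$. The second line of \eqref{factor} now gives $(a\otimes\id)(v+\lambda)\Psi g=0$. For homogeneous $a$, the terms $(a\otimes\id)\Psi_jg$ land in different factors. As in Step 4, we conclude from \eqref{ode} that $(a\otimes\id)\Psi g=(a\otimes\id)\Delta_0g$. Summing over the components $g$ proves (ii).
\end{proof}

\end{document}
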